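\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\title[Weil--Petersson hypersurfaces]{Besov functions, the two-phase problem for
harmonic measure, and Weil--Petersson hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A curve belongs to the integrable Teichm\"uller space $T_p$ exactly when the
logarithm of the derivative of its conformal welding is a critical Besov function.
We prove the corresponding theorem in every dimension. For a Reifenberg flat
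hypersurface in $\R^{d+1}$, $0<p\le\infty$, and $s>0$ with $s\ge d/p$, the logarithm
of the ratio of the two harmonic measures lies in $B^s_{p,p}$ if and only if the
hypersurface is Ahlfors regular and its unit normal lies in $B^s_{p,p}$. No
rectifiability is assumed, and in the critical case the hypersurface need not be
locally a graph. The same class is characterized by the Poisson kernel, by
$\beta$-numbers, and by an analogue of the pre-Schwarzian derivative. For two-sided
NTA domains, the regularity holds without flatness outside a closed set of dimension
at most $d-2$.
\end{abstract}

\maketitle

\section{Introduction}\label{1}

The integrable Teichm\"uller space $T_p$, which originates in the work of Cui
\cite{Cu} and Takhtajan and Teo \cite{TT} for $p=2$, parametrizes a family of plane
curves with many different descriptions. Let $F$ be a conformal map of the unit disk
onto a bounded quasidisk. Matsuzaki and Wei \cite{MW} showed, for all $p\ge1$, that
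its boundary belongs to $T_p$ if and only if $\log F'$ lies in the analytic Besov
space $\widehat\cB_p$, and if and only if the Schwarzian derivative of $F$ is
$p$-integrable in the hyperbolic metric. Another equivalent condition is that the
logarithm of the derivative of the conformal welding lie in $B^{1/p}_{p,p}$. This is
due to Shen \cite{Sh} for $p=2$; see \cite{TS,WM,Ma} for other exponents. Bishop
\cite{Bi} characterized the curves of $T_2$, the Weil--Petersson curves, by the
square summability of their $\beta$-numbers.

These theorems can be read as statements about harmonic measure, and in that form
they make sense where there is no Riemann map. Let $\Sigma\subset\R^{n}$, $n=d+1$,
separate two domains $\Omega^\pm$ with Green functions $u^\pm$ and harmonic measures
$\omega^\pm$. Let $\sigma$ be its surface measure and $\nu$ its unit normal. The
functions
$$
k=\frac{d\omega^+}{d\sigma},\qquad h=\frac{d\omega^-}{d\omega^+},\qquad
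\alpha_m=\frac{\rho^{m+1}|\nabla^{m+1}u^+|}{u^+}
\quad(\rho=\operatorname{dist}(\cdot,\Sigma))
$$
take the places of $1/|F'|$, the derivative of the welding, and the pre-Schwarzian
($m=1$) or Schwarzian ($m=2$) derivative.

Recovering the regularity of $\Sigma$ from $k$ or from $h$ is known as the one-phase
or the two-phase problem for harmonic measure. Under Reifenberg flatness, the
one-phase problem was solved for H\"older data by Alt and Caffarelli \cite{AC},
Jerison \cite{Je}, and Kinderlehrer and Nirenberg \cite{KN}, and for VMO data by
Kenig and Toro \cite{KT1,KT2,KT3}. The two-phase problem was solved for H\"older
data by Engelstein \cite{En}, and for VMO data by Kenig and Toro \cite{KT4} and Prats
and Tolsa \cite{PT}. The Besov spaces of Teichm\"uller theory lie in VMO, but in no
H\"older class. In the plane, a Besov regularity theorem of a related kind was
obtained by Tolsa \cite{To} for the Beurling transform on flat Lipschitz domains.

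We solve both problems for all the spaces $B^s_{p,p}$ with
\begin{equation}\label{range}
0<p\le\infty,\qquad s>0,\qquad s\ge d/p .
\end{equation}
Write $\cB^s_p(\Sigma)$ for this space on $\Sigma$ and put $m=\lfloor s\rfloor+1$.
Our main result (Theorem \ref{main}) states that, if $\Sigma$ is Reifenberg flat with
a constant depending only on $n$, then
\begin{align*}
\log h\in\cB^s_p(\Sigma)
&\iff \Sigma\text{ is Ahlfors regular and }\log k\in\cB^s_p(\Sigma)\\
&\iff \Sigma\text{ is Ahlfors regular and }\nu\in\cB^s_p(\Sigma)\\
&\iff \sum_{(x,r)}\bigl(r^{-s}\beta_m(x,r)\bigr)^p r^d<\infty
\iff \int(\rho^{-s}\alpha_m)^p\,\frac{dX}{\rho}<\infty .
\end{align*}
Here $\beta_m$ measures the distance from $\Sigma$ to graphs of polynomials of degree
$m$, the sum runs over dyadic locations and scales, and the integral is taken near
$\Sigma$. The first condition assumes nothing about $\sigma$, not even that it is
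finite. The cases $p=\infty$, $s\notin\mathbb N$, and $d=1$, $s=1/p$, $p\ge1$, are
the subject of the H\"older and the planar theorems cited above. To our knowledge,
the two-phase statement is new for every finite $p$ when $d\ge2$.

The critical line $s=d/p$ defines $p$-Weil--Petersson hypersurfaces in all
dimensions. For $p=2$ their regularity is $H^{1+d/2}$, the exponent that also governs
the weak immersions of Martino and Rivi\`ere \cite{MR}. On this line, for $p>1$, the
data may be unbounded and $\Sigma$ may spiral, although $s$ can be arbitrarily large.
Hence the Lipschitz bounds, the nondegeneracy, and the hodograph transform on which
the H\"older theory rests are not available.

Section \ref{2} defines the Besov spaces and encodes a Besov function by a weight, a
slowly varying majorant of its oscillation in position and scale, much like the
frequency envelopes of Tao \cite{Ta}. Section \ref{3} shows that a weighted bound for
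$\alpha_m$ controls the lower derivatives with a gain in the exponent (Lemma
\ref{taylor}). This gain is what makes every nonlinear term negligible.

Section \ref{4} contains the central estimate: a weight that dominates any one of
the boundary data dominates $\alpha_m$ pointwise (Theorem \ref{key}). We blow up at a
point where the ratio is almost maximal, following Simon's proof of the Schauder
estimates \cite{Si}. The linearization of flat free boundaries to Neumann and
transmission problems is familiar from \cite{AC,AW,De,DFS}, and comparison with
polynomials of higher degree from \cite{DS}. Here we obtain the linearized boundary
conditions from integrals over the domains, so that the data need to be controlled
only in the mean.

Section \ref{5} proves the main theorem. Combining its local form with the structure
theorem of Badger, Engelstein and Toro \cite{BET}, we then remove the flatness
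assumption from the two-phase problem (Theorem \ref{nonflat}). Section \ref{6}
identifies our class with $T_p$ in the plane (Proposition \ref{plane}) and shows that
$p=1$ is the threshold for $C^1$ regularity in every dimension (Proposition
\ref{threshold}).

\section{Besov functions on flat hypersurfaces}\label{2}

Throughout, $n=d+1\ge2$, and $\Sigma\subset\R^n$ is a compact connected set whose
complement has two components, $\Omega^+$ (bounded) and $\Omega^-$, each with
boundary $\Sigma$. The Green functions $u^\pm$ have fixed finite poles and are
extended by zero, so that $\omega^\pm=\Delta u^\pm$ away from the poles. We drop the
sign in statements that hold on either side. We set $\sigma=\mathcal H^d|_\Sigma$, and
call $\Sigma$ \emph{Ahlfors regular} if $\sigma(B(x,r))\asymp r^d$ for $x\in\Sigma$
and $r\le1$. A \emph{dyadic} number is one of the form $2^{-j}$, $j\ge0$. The
parameters $s,p$ always satisfy \eqref{range}.

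\begin{definition}
$\Sigma$ is \emph{$\delta$-flat} if there is $R>0$ such that, for each $x\in\Sigma$
and $r\le R$, some unit vector $e$ satisfies
$$
\{X\in B(x,r)\mid \pm(X-x)\cdot e>\delta r\}\subset\Omega^\pm .
$$
We then put $A^\pm(x,r)=x\pm re/2$. We call $\Sigma$ \emph{vanishing flat} if it is
$\delta$-flat for every $\delta>0$, and \emph{$\delta$-normalized} if one can take
$R=1/\delta$ and the poles are at distance at least $1/\delta$ from $\Sigma$.
\end{definition}

A $\delta$-flat $\Sigma$ becomes $\delta$-normalized after dilation by a large power
of $2$. For small $\delta$, both $\Omega^\pm$ are NTA domains \cite[Section 3]{KT1}.
We use the following standard facts. They hold at scales $r\le c/\delta$ for a
$\delta$-normalized $\Sigma$, with constants independent of $\Sigma$.

\begin{itemize}
\item[(F1)] Each $X\in\Omega\cap B(x,r)$ is joined to $A(x,r)$ by a unit speed path
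$\gamma:[0,\ell]\to\Omega$ with $\ell\lesssim r$ and
$\rho(\gamma(t))\asymp\rho(X)+t$.
\item[(F2)] We have $\sigma(B(x,r))\gtrsim r^d$. If $\delta$ is small in terms of
$\eps>0$, then for $t\le r$ a $t$-separated subset of $\Sigma\cap B(x,r)$ has at most
$C_\eps(r/t)^{d+\eps}$ points.
\item[(F3)] The function $u(x+r\,\cdot)/u(A(x,r))$ has bounded H\"older norm on the
unit ball for some positive exponent. Moreover
$\omega(B(x,r))\asymp r^{d-1}u(A(x,r))$, and $\omega$ is doubling; see
\cite[Section 4]{JK}.
\end{itemize}

If such a $\Sigma$ is Ahlfors regular, then $\Omega^+$ has finite perimeter and its
reduced boundary has full $\sigma$-measure. We denote the inner unit normal by $\nu$.

\begin{definition}
For $m\ge1$, $x\in\Sigma$, and $r>0$, set
$$
\beta_m(x,r)=\frac1r\,\inf\ \sup_{y\in\Sigma\cap B(x,r)}|y_n-q(y')| .
$$
The infimum is over orthonormal coordinates $y=(y',y_n)$ centered at $x$ and
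polynomials $q$ of degree at most $m$ with $|\nabla q|\le1$ for $|y'|\le r$.
\end{definition}

Thus $\beta_1$ is the usual number of Jones. If $\Omega^\pm$ are NTA and
$\beta_1(x,r)\to0$ uniformly as $r\to0$, then $\Sigma$ is vanishing flat. Indeed,
the two parts of a ball outside a thin slab containing $\Sigma$ must lie in different
domains, since both domains contain corkscrew balls.

Let $\cD_j$ be the set of pairs $(x,2^{-j})$ with $x$ in a maximal
$2^{-j-2}$-separated subset of $\Sigma$, and let $\cD=\bigcup_{j\ge0}\cD_j$. For
$z=(x,r)$ write $B_z=B(x,r)$. For $\lambda:\cD\to[0,\infty)$ set
$$
\|\lambda\|_{s,p}=\Bigl(\sum_{(x,r)\in\cD}\bigl(r^{-s}\lambda(x,r)\bigr)^p r^d\Bigr)^{1/p},
\qquad \|\lambda\|_{s,\infty}=\sup_{\cD}r^{-s}\lambda(x,r).
$$
For $s=d/p$ this is the $\ell^p$-norm. By \eqref{range}, a sequence of finite norm
lies in $\ell^q$ for some $q<\infty$, and so tends to zero uniformly as $r\to0$.

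\begin{definition}
Let $f$ be defined $\mu$-a.e.\ on $\Sigma$, where $\mu$ is $\sigma$ or $\omega^+$. We
write $f\in\cB^s_p(\Sigma)$ if $f=\sum_{j\ge0}f_j$ $\mu$-a.e., where
$f_j\in C^\infty(\R^n)$ and, for every $l\ge0$, the sequence
\begin{equation}\label{coeff}
\lambda(z)=\max_{i\le l}\,2^{-ij}\sup_{B_z}|\nabla^if_j|\qquad(z\in\cD_j)
\end{equation}
satisfies $\|\lambda\|_{s,p}<\infty$.
\end{definition}

\begin{remark}
This is the usual trace space of $B^{s+1/p}_{p,p}(\R^n)$: the Littlewood--Paley
decomposition gives such a series, and the atomic decomposition \cite{FJ} gives the
converse. If $\Sigma$ is Ahlfors regular and $0<s<1\le p<\infty$, it consists of all
$f\in L^p(\sigma)$ with
$\iint|f(x)-f(y)|^p|x-y|^{-d-sp}\,d\sigma\,d\sigma<\infty$; see \cite{JW}. For
$p=\infty$ it is the H\"older--Zygmund class. Our proofs use only the definition.
\end{remark}

For points $z=(x,r)$ and $\zeta=(y,t)$ of the hyperbolic space
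$\R^n\times(0,\infty)$, put $D=\sqrt{rt}\,\exp(d_{\rm hyp}(z,\zeta)/2)$. Then
$\max\{r,t,|x-y|\}\le D\le\max\{r,t\}+|x-y|$. For $b>0$ set
$$
\kappa(z,\zeta)=(D/r)^b(D/t)^{1/4}\ge1 .
$$

\begin{definition}
A \emph{$b$-weight} is a finite function $W$ on $\R^n\times(0,\infty)$ such that
$W(x,r)\ge r^b$ and $W(\zeta)\le\kappa(z,\zeta)W(z)$ for all $z,\zeta$. For
$X\notin\Sigma$ we write $W(X)=W(X,\rho(X))$.
\end{definition}

The triangle inequality gives
$\kappa(z,\zeta')\le\kappa(z,\zeta)\kappa(\zeta,\zeta')$. Hence, for any bounded
$\lambda\ge0$ defined on a set of pairs,
\begin{equation}\label{envelope}
W(z)=r^b+\sup_\zeta\frac{\lambda(\zeta)}{\kappa(z,\zeta)}
\end{equation}
is a $b$-weight with $W\ge\lambda$. If $\lambda$ tends to zero uniformly as
$r\to0$, so does $W$. If $W$ is a $b$-weight, so are $MW$ and $W+c$ for $M\ge1$ and
$c\ge0$.

\begin{lemma}\label{weight}
Let $\Sigma$ be vanishing flat and $b>s$. If $\|\lambda\|_{s,p}<\infty$, then there
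is a $b$-weight $W$ with $W\ge\lambda$ on $\cD$ and $\|W\|_{s,p}<\infty$.
\end{lemma}

\begin{proof}
For $p=\infty$ take $W=r^b+Cr^s$. Otherwise take \eqref{envelope} and fix
$0<\eps<(b-s)p$. By (F2), $r^b$ has finite norm. For fixed $\zeta=(y,t)\in\cD$,
grouping the pairs $z$ according to $r$ and the dyadic size of $D$ gives
\begin{align*}
\sum_{z\in\cD}\frac{r^{d-sp}}{\kappa(z,\zeta)^{p}}
&\lesssim\sum_{D\ge t}\sum_{r\le D}\Bigl(\frac Dr\Bigr)^{d+\eps}r^{d-sp}
\Bigl(\frac rD\Bigr)^{bp}\Bigl(\frac tD\Bigr)^{p/4}\\
&\lesssim\sum_{D\ge t}D^{d-sp}\Bigl(\frac tD\Bigr)^{p/4}\lesssim t^{d-sp}.
\end{align*}
Bound the $p$-th power of the supremum in \eqref{envelope} by the sum of the $p$-th
powers, and sum first in $z$.
\end{proof}

The next lemma needs no flatness. Let $\mu$ be a doubling measure with support
$\Sigma$, and put
$$
G_r=\sum_{\zeta=(y,t)\in\cD,\ t\le r}\lambda(\zeta)\mathbf 1_{B_\zeta}.
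$$

\begin{lemma}\label{tail}
{\rm (i)} If $\lambda\in\ell^q$ with $q<\infty$, then for every $L>0$ the mean
$\fint_{B(x,r)}e^{LG_r}d\mu$ is bounded uniformly in $x\in\Sigma$ and dyadic $r$.
{\rm (ii)} If $\|\lambda\|_{s,p}<\infty$, then
$\Lambda(x,r)=\fint_{B(x,r)}(e^{2G_r}-1)\,d\mu$ satisfies
$\|\Lambda\|_{s,p}<\infty$.
\end{lemma}

\begin{proof}
(i) As $\mu$ is doubling and $\Sigma$ is connected, there is $\tau>0$ such that
$\mu(B_\zeta)\lesssim(t/r)^\tau\mu(B(x,r))$ whenever $t\le r$ and $B_\zeta$ meets
$B(x,r)$. Let $\lambda_t$ be the $\ell^q$-norm of $\lambda$ over the pairs of radius
$t$ with this property. Balls of equal radius have bounded overlap. Hence, for
$N\ge\max\{q,1\}$,
\begin{equation}\label{moment}
\Bigl(\fint_{B(x,r)}G_r^N d\mu\Bigr)^{1/N}
\le C\sum_{t\le r}(t/r)^{\tau/N}\lambda_t\le C'N\sup_{t\le r}\lambda_t ,
\end{equation}
with constants independent of $N$. The supremum tends to zero uniformly as $r\to0$.
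Summing the exponential series proves (i) for small $r$, and the finitely many
remaining generations add a bounded function to $G_r$.

(ii) For $p=\infty$ we have $G_r\lesssim r^s$. For $p<\infty$ take $q=p$ and
$N=\max\{p,2\}$. The inequality $e^{2G}-1\le2Ge^{2G}$, the Cauchy--Schwarz
inequality, (i), and \eqref{moment} give
$\Lambda(x,r)^p\lesssim\sum_{t\le r}(t/r)^{\tau p/(2N)}\lambda_t^p$. Multiply by
$r^{d-sp}\le t^{d-sp}$ and sum over $\cD$. Each $B_\zeta$ meets a bounded number of
balls of each larger radius, so the sum is finite.
\end{proof}

For $f=\sum f_j\in\cB^s_p(\Sigma)$ and dyadic $r$, let $S_r=\sum_{2^{-j}\ge r}f_j$ and
$$
\Theta_m(x,r)=\sum_{i=1}^m\Bigl(r^i\sup_{B(x,r/2)}|\nabla^iS_r|\Bigr)^{m/i}
+\fint_{B(x,r)}\bigl(e^{2|f-S_r|}-1\bigr)d\mu\qquad(x\in\Sigma).
$$

\begin{lemma}\label{data}
Let $\mu$ be doubling and $f\in\cB^s_p(\Sigma)$.
{\rm (i)} $\Theta_1$ is bounded and tends to zero uniformly as $r\to0$. In
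particular, $f\in{\rm VMO}(\mu)$.
{\rm (ii)} If $\Sigma$ is vanishing flat and $s<b<m=\lfloor s\rfloor+1$, then
$\Theta_m\le W$ for some $b$-weight with $\|W\|_{s,p}<\infty$.
\end{lemma}

\begin{proof}
Take $\lambda$ as in \eqref{coeff} with $l=\lfloor s\rfloor+1$. Then
$|f-S_r|\le G_r$. By doubling, the last term of $\Theta_m(x,r)$ is bounded by a
constant times the sum of $\Lambda$ over boundedly many nearby pairs of radius $r$ in
$\cD$. For dyadic $t\ge r$, the ball $B(x,r/2)$ lies in $B_{z_t}$ for some
$z_t\in\cD$ of radius $t$. Therefore
$$
r^i\sup_{B(x,r/2)}|\nabla^iS_r|\le\sum_{t\ge r}(r/t)^i\lambda(z_t).
$$
These two bounds prove (i). For (ii), apply Lemma \ref{weight} to $\lambda+\Lambda$.
Then $\lambda(z_t)\lesssim\min\{1,(t/r)^bW(x,r)\}$. The last sum is $\lesssim W$ for
$i=m$, and it is $\lesssim\min\{1,W^{i/b}\}\le W^{i/m}$ for $i\le m-1<b$. A constant
multiple of $W$ has the required property.
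\end{proof}

\section{The pre-Schwarzian derivative of the Green function}\label{3}

On either side of $\Sigma$, set $\alpha_j=\rho^{j+1}|\nabla^{j+1}u|/u$ for $j\ge1$.
By Harnack's inequality, each $\alpha_j$ is bounded near $\Sigma$ by a constant
depending only on $n$ and $j$. We write $\mathbb H^\pm=\{\pm x_n>0\}$ and
$\R^d=\{x_n=0\}$.

\begin{lemma}\label{compact}
Consider a sequence of $\delta$-normalized hypersurfaces through $0$ with
$\delta\to0$. After rotations, $\Sigma\to\R^d$ locally and
$u^\pm/u^\pm(\pm e_n)\to\max\{\pm x_n,0\}$ locally uniformly. Consequently, for
fixed $j$ and $L$, the quantities $\alpha_j$ and $\rho|\nabla u|/u-1$ tend to zero
uniformly on $\{0<\rho\le L\}$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Rotate so that $e=e_n$ for the ball $B(0,\delta^{-1/2})$. By (F3) and Harnack's
inequality, every subsequence has a further subsequence whose limit is positive and
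harmonic in $\mathbb H^\pm$ and vanishes continuously on $\R^d$. Such a function is
linear. For the second assertion at a point $X$, move a nearest point of $\Sigma$ to
$0$ and dilate by $1/\rho(X)$.
\end{proof}

Since $|\nabla\log|\nabla u||\lesssim\alpha_1/\rho$, for any $\eps>0$ we can choose
$\delta$ so that, along the paths of (F1) at bounded scales,
\begin{equation}\label{harnack}
\Bigl|\log\frac{|\nabla u(\gamma(t'))|}{|\nabla u(\gamma(t))|}\Bigr|
\le\eps\log\frac{\rho(X)+t'}{\rho(X)+t}\qquad(t\le t').
\end{equation}
We also need Taylor's formula along a path. If $P$ is the Taylor polynomial of degree
$m$ of a smooth function $v$ at $A$, and $\gamma$ joins $X$ to $A$, then
\begin{equation}\label{remainder}
|\nabla^i(v-P)(X)|\lesssim\int_\gamma|X-Y|^{m-i}|\nabla^{m+1}v(Y)|\,|dY|
\qquad(0\le i\le m).
\end{equation}
This follows by differentiating the Taylor polynomial with respect to its center.

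Let $1\le j<m$, $R\ge2$, and $R\rho(X)\le1$. Choose units in which
$\rho(X)=|\nabla u(X)|=1$. Let $x\in\Sigma$ be nearest to $X$, and let $\gamma$ join
$X$ to $A=A(x,R)$ as in (F1). By \eqref{harnack},
$|\nabla^lu(A)|\lesssim R^{1+\eps-l}$ for $l\ge1$. So the Taylor polynomial of $u$
at $A$ satisfies $|\nabla^{j+1}P(X)|\lesssim R^{\eps-j}$, and \eqref{remainder}
yields
\begin{equation}\label{lower}
\alpha_j(X)\lesssim R^{\eps-j}+\int_0^\ell(1+t)^{\eps-j-1}\alpha_m(\gamma(t))\,dt,
\qquad \ell\lesssim R.
\end{equation}
The flatness required here depends only on $n$ and $\eps$.

\begin{lemma}\label{taylor}
Let $m\ge1$ and $m-1<b<m$. There are $\delta,C>0$ and $\theta>1/m$, depending only
on $n,m,b$, with the following property. Suppose that $\Sigma$ is
$\delta$-normalized, $W$ is a $b$-weight, and $\alpha_m\le W$ on
$\Omega\cap\{\rho\le1\}$.
\begin{itemize}
\item[(i)] On the same set, $\alpha_j\le C\min\{1,W\}^{j\theta}\le CW^{j/m}$ for
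$1\le j<m$.
\item[(ii)] Let $A\in\Omega$, $r=\rho(A)$, and $2\le L\le1/r$. If $P$ is the Taylor
polynomial of degree $m$ of $u$ at $A$, then on $\Omega\cap B(A,Lr)$,
$$
r^{-1}|u-P|+(\rho/r)^{1/3}|\nabla(u-P)|\le CL^CW(A)|\nabla u(A)| .
$$
\item[(iii)] $\beta_m(x,r)\le CW(x,r)$ for $x\in\Sigma$ and $r\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\eps\le1/12$ so small that $\theta=(1-\eps)/b>1/m$. The paths below stay where
$\rho$ is bounded. Where $\rho>1$ on them, Lemma \ref{compact} gives
$\alpha_m\le1\le W$. Thus $\alpha_m\le W$ along all of these paths.

(i) Let $E=W(X)$. We may assume $E\le2^{-b}$. Take $R=E^{-1/b}$ in \eqref{lower},
which is allowed because $E\ge\rho(X)^b$. Since $W(\gamma(t))\lesssim E(1+t)^b$ and
$b>j$,
$$
\alpha_j(X)\lesssim R^{\eps-j}+ER^{b+\eps-j}=2R^{\eps-j}\le2E^{j\theta}.
$$

(ii) Choose units with $r=|\nabla u(A)|=1$, and let $x\in\Sigma$ be nearest to $A$.
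Join both $X\in\Omega\cap B(A,L)$ and $A$ to $A(x,2L)$ by (F1). The weight inequality
and \eqref{harnack} give $|\nabla^{m+1}u|\lesssim L^CW(A)\rho^{-m-1/3}$ on these two
paths. On the second path $\rho\gtrsim1$. On the first,
$|X-\gamma(t)|\lesssim\rho(\gamma(t))\asymp\rho(X)+t$. Now apply \eqref{remainder}
with $i=0,1$. The integral $\int_0^\ell(\rho(X)+t)^{-i-1/3}dt$ is $\lesssim L^{2/3}$
for $i=0$ and $\lesssim\rho(X)^{-1/3}$ for $i=1$.

(iii) Since $\beta_m\le1$, we may assume that $E=W(x,r)$, and hence $r$, is small.
Let $P$ be the Taylor polynomial at $A=A(x,r)$, and normalize so that $x=0$, $r=1$,
and $\nabla u(A)=e_n$. By (ii), $|P|\lesssim E$ on $\Sigma\cap B(0,1)$. By (i),
$|\nabla^{j+1}P|\lesssim E^{j/m}$ on $B(0,2)$ for $1\le j\le m$. So $\{P=0\}$ is a
graph $y_n=g(y')$ over $|y'|\le1$ with small slope. Repeated differentiation of
\begin{equation}\label{implicit}
\nabla g(y')=-(\nabla'P/\partial_nP)(y',g(y'))
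\end{equation}
gives $|\nabla^{j+1}g|\lesssim E^{j/m}$ for $1\le j\le m$. Hence $g$ is within $O(E)$
in $C^1$ of its Taylor polynomial $q$ of degree $m$, and $|y_n-q(y')|\lesssim E$ on
$\Sigma\cap B(0,1)$.
\end{proof}

We close this section with two facts on boundary values, which are known from
\cite[Appendix A]{KT3}. We indicate the proofs.

\begin{lemma}\label{rellich}
Let $\Sigma$ be $\delta$-flat with $\delta$ small, and Ahlfors regular.
\begin{itemize}
\item[(i)] At $\sigma$-almost every point where $\nabla u^\pm$ has a nontangential
limit, this limit is $\pm k^\pm\nu$, where $k^\pm$ is the density of the absolutely
continuous part of $\omega^\pm$.
\item[(ii)] Suppose that $\omega^+=k\sigma$ with $k>0$ a.e.\ and $k\in L^4(\sigma)$.
Let $K,\phi$ be smooth, with $\phi$ compactly supported away from the pole, and put
$$
Q(\xi)=|\xi|^2\partial_n\phi-2\xi_n\,\xi\cdot\nabla\phi+\partial_n(K\phi).
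$$
Then $\int_{\Omega^+}Q(\nabla u^+)\,dX=\int_\Sigma\phi\,(k^2-K)\,\nu_n\,d\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Consider $u^+$, and let $\xi$ be the limit at a point $x$ of the reduced
boundary. Integration along the paths of (F1) gives
$u^+(X)=\xi\cdot(X-x)+o(|X-x|)$ in every nontangential region. By (F3),
$u^+(x+rX)/r$ converges locally uniformly to
$(\xi\cdot X)\mathbf 1_{\{X\cdot\nu(x)>0\}}$. This limit is continuous and
nonnegative, so $\xi=|\xi|\nu(x)$. Taking Laplacians, we get
$\omega^+(B(x,r))/\sigma(B(x,r))\to|\xi|$.

(ii) By (F3), the nontangential maximal function of $\nabla u^+$ near $\Sigma$ is
dominated by the Hardy--Littlewood maximal function of $k$. By the local Fatou
theorem \cite[Theorem 6.4]{JK} and (i), $\nabla u^+\to k\nu$ nontangentially
$\sigma$-a.e. On such a domain, the Gauss--Green formula holds for continuous vector
fields with integrable divergence, nontangential limits a.e., and nontangential
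maximal function in $L^2(\sigma)$; see \cite[Section 2.3]{HMT}. Apply it to
$\phi\,(|\nabla u^+|^2e_n-2\partial_nu^+\nabla u^++Ke_n)$, whose divergence is
$Q(\nabla u^+)$.
\end{proof}

\section{Pointwise estimates from the boundary data}\label{4}

Fix an even function $\chi\in C_c^\infty(-\frac14,\frac14)$ equal to $1$ near $0$.
For $\psi\in C_c^\infty(\R^d)$ we always write $\phi(x)=\psi(x')\chi(x_n)$. We call
$\psi$ \emph{admissible} if it is a partial derivative of order $m$ of a function in
$C_c^\infty(\R^d)$.

\begin{lemma}\label{liouville}
Let $w$ be harmonic in $\mathbb H^+$, continuous on its closure, and of polynomial
growth, with $\nabla w$ square integrable on bounded sets. Suppose that $w(\cdot,0)$
is a polynomial, or that $\int_{\mathbb H^+}\nabla w\cdot\nabla\phi=0$ for all
admissible $\psi$. Then $w$ is a polynomial.
\end{lemma}

\begin{proof}
In the second case, the derivatives of order $m$ of the weak normal derivative of $w$
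vanish, so this distribution is a polynomial. Subtract a harmonic polynomial with the
same Dirichlet or Neumann data, extend by odd or even reflection, and apply
Liouville's theorem.
\end{proof}

\begin{theorem}\label{key}
Let $m\ge1$ and $m-1<b<m$. There are $\delta,C>0$, depending only on $n,m,b$, with
the following property. Let $\Sigma$ be $\delta$-normalized and let $W$ be a
$b$-weight. Suppose that one of the following conditions holds for all $x\in\Sigma$
and all dyadic $r$:
\begin{itemize}
\item[(a)] $\omega^-=h\omega^+$ and
$\fint_{B(x,r)}|he^{-S_r}-1|\,d\omega^+\le W(x,r)$;
\item[(b)] $\Sigma$ and $k$ are as in Lemma {\rm\ref{rellich} (ii)} and
$r^{-d}\int_{B(x,r)}|k^2e^{-2S_r}-1|\,d\sigma\le W(x,r)$;
\item[(c)] $\Sigma$ is Ahlfors regular and
$r^{-d}\int_{B(x,r)}|\nu-S_r|\,d\sigma\le W(x,r)$;
\item[(d)] $\beta_m(x,r)\le W(x,r)$.
\end{itemize}
Here $S_r$ is a smooth function on $\R^n$, vector-valued in {\rm (c)}, such that
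\begin{equation}\label{Sr}
r^j|\nabla^jS_r|\le W(x,r)^{j/m}\quad\text{on }B(x,r/2)\qquad(1\le j\le m).
\end{equation}
Then $\alpha_m\le CW$ on $\Omega^+\cap\{\rho\le1\}$. In cases {\rm (a)} and
{\rm (d)}, the same holds on $\Omega^-\cap\{\rho\le1\}$.
\end{theorem}

\begin{proof}
We work on both sides of $\Sigma$ in cases (a) and (d), and on $\Omega^+$ alone in
cases (b) and (c).

\smallskip
\emph{Step 1: the blow-up.}
Suppose that the theorem fails. Then there is a sequence of examples, all in the same
case, with $\delta\to0$ and
$$
M=\sup_{0<\rho(X)\le1}\frac{\alpha_m(X)}{W(X)}\to\infty .
$$
Adding a small positive constant to each $W$, we may assume that each $M$ is finite.
We suppress the index of the sequence and pass to subsequences freely. All limits and
symbols $o(\cdot)$ refer to this sequence.

Choose $X_0$ with $E:=\alpha_m(X_0)\ge MW(X_0)/2$. By Lemma \ref{compact}, $E\to0$,
and so $\rho(X_0)^b\le2E/M\to0$. Let $r$ be dyadic with $r/2<\rho(X_0)\le r$. Move a
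point of $\Sigma$ nearest to $X_0$ to the origin and dilate by $1/r$. Rotate, and
multiply $u^\pm$ by constants, so that $u^\pm\to\max\{\pm x_n,0\}$. Then
$\omega^\pm\to dx'$ weakly. These operations multiply $h$ and $k$ by constants, which
we absorb into $S=S_r$. We keep the same names for the transformed objects. The
weight inequality gives
\begin{equation}\label{small}
MW=O(E),\qquad W=o(E)
\end{equation}
on compact subsets of $\R^n\times(0,\infty)$.

Let $P^\pm$ be the Taylor polynomial of degree $m$ of $u^\pm$ at $\pm e_n$. It is
harmonic, and $P^\pm\to\pm x_n$. Put $v^\pm=(u^\pm-P^\pm)/E$ on
$\overline{\Omega^\pm}$. Lemma \ref{taylor} (ii), applied to the weight $MW$, shows
that for each $L\ge2$, eventually,
$$
|v|+\rho^{1/3}|\nabla v|\le CL^C\quad\text{on }\Omega\cap B(0,L).
$$
By (F1), the functions $v$ are uniformly H\"older continuous with exponent $2/3$ on
bounded parts of $\overline\Omega$. By (F2), the gradients $\nabla v$ are bounded in
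$L^2$ there. Hence $v^\pm$ converges to a function $w^\pm$ that is harmonic in
$\mathbb H^\pm$, continuous on its closure, and of polynomial growth. More precisely,
$v(Y)\to w(Y_\infty)$ whenever $\overline\Omega\ni Y\to Y_\infty$, and
$\mathbf 1_\Omega\nabla v\to\mathbf 1_{\mathbb H}\nabla w$ weakly in $L^2_{\rm loc}$.

We have $|\nabla^{m+1}v|=E^{-1}\alpha_m\,u\,\rho^{-m-1}$. Evaluating at $X_0$ shows
that $\nabla^{m+1}w\not\equiv0$ on the side containing $X_0$. On the other hand,
$\alpha_m\le MW$ gives
$$
|\nabla^{m+1}w(Y)|\lesssim|Y|^{b-m}\qquad\text{for }|Y_n|\ge|Y|/2\ge1 .
$$
A polynomial that tends to zero at infinity in an open cone vanishes identically. We
therefore reach a contradiction once we prove that $w$ is a polynomial on each side
under consideration.

\smallskip
\emph{Step 2: comparison with the domain $\{P>0\}$.}
Call a sequence of smooth functions $G$ \emph{slow} if, locally uniformly,
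$$
G=O(1),\qquad \nabla^jG=o(E^{j/m})\quad(1\le j\le m).
$$
By the chain rule, sums, products, and smooth functions of slow sequences are slow.
Since $\theta>1/m$, Lemma \ref{taylor} (i) and \eqref{small} show that $\nabla P$ is
slow. By \eqref{Sr} and \eqref{small}, $S-S(0)$ is slow on the slab $|x_n|\le1/4$.

On each bounded set, $\{P^\pm=0\}$ is eventually a graph $x_n=g^\pm(x')$ with
$g^\pm\to0$. By \eqref{implicit} and induction on the order of differentiation,
$\nabla g$ is slow, and so is $G(x',g(x'))$ for every slow $G$. Integration by parts
gives
\begin{equation}\label{model}
\int_{\R^d}\psi(x')\,G(x',g(x'))\,dx'=o(E)
\qquad(G\text{ slow, }\psi\text{ admissible}).
\end{equation}

On $\Sigma$ we have $P=-Ev$. Since $\partial_nP^\pm\to\pm1$, this means that
\begin{equation}\label{height}
y_n=g^\pm(y')\mp E\,w^\pm(y',0)+o(E)
\end{equation}
uniformly for bounded $y\in\Sigma$. Thus $\Sigma$ lies in a layer of thickness $o(E)$
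about a graph. By connectedness, the region above this layer lies in $\Omega^+$ and
the region below it lies in $\Omega^-$. Consequently, if continuous functions $\Psi$
supported in a fixed compact set converge uniformly to $\Psi_\infty$, then
\begin{equation}\label{layer}
\int_{\Omega^\pm}\Psi-\int_{\{P^\pm>0\}}\Psi
=E\int_{\R^d}w^\pm\Psi_\infty\,dx'+o(E).
\end{equation}

\smallskip
\emph{Step 3: case {\rm (a)}.}
Subtracting the two equations \eqref{height}, we find that
$(g^+-g^-)/E\to w^++w^-$ locally uniformly on $\R^d$. Since
$\nabla^{m+1}g^\pm=o(E)$, the restriction of $w^++w^-$ to $\R^d$ is a polynomial.

Let $H=e^S$. Covering the support of $\phi$ by unit balls centered on $\Sigma$ and
using \eqref{small}, we get $\int\phi\,(h-H)\,d\omega^+=o(E)H(0)$ for every $\psi$.
Take $\int\psi\ne0$. As $\omega^\pm\to dx'$, it follows that $H(0)\to1$. So $H$ is
slow, $H\to1$ in $C^1$ on the support of $\phi$, and
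\begin{equation}\label{flux}
\int_{\Omega^+}\nabla u^+\cdot\nabla(H\phi)-\int_{\Omega^-}\nabla u^-\cdot\nabla\phi
=\int\phi\,(h-H)\,d\omega^+=o(E).
\end{equation}
Now let $\psi$ be admissible. Green's formula and \eqref{model} give
$$
\int_{\{P^+>0\}}\nabla P^+\cdot\nabla(H\phi)
=-\int_{\R^d}\psi\,\frac{H|\nabla P^+|^2}{|\partial_nP^+|}(x',g^+(x'))\,dx'=o(E).
$$
The integrand on the left tends to $\partial_n\phi$, which vanishes on $\R^d$. By
\eqref{layer}, its integral over $\Omega^+$ is also $o(E)$. In the same way,
$\int_{\Omega^-}\nabla P^-\cdot\nabla\phi=o(E)$. We may therefore replace $u^\pm$ by
$u^\pm-P^\pm$ in \eqref{flux}. Dividing by $E$, we obtain in the limit
$$
\int_{\mathbb H^+}\nabla w^+\cdot\nabla\phi=\int_{\mathbb H^-}\nabla w^-\cdot\nabla\phi .
$$
Lemma \ref{liouville} now applies to both the sum and the difference of
$w^+(x',x_n)$ and $w^-(x',-x_n)$. Hence $w^\pm$ are polynomials.

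\smallskip
\emph{Step 4: case {\rm (b)}.}
Let $K=e^{2S}$. By the hypothesis and (F2), $k^2\ge K(0)/2$ on a subset of
$B(0,1/4)$ of $\sigma$-measure $\gtrsim1$. Since $\omega^+(B(0,1))$ is bounded, so is
$K(0)$. Thus $K$ is slow and we may assume that it tends to a constant $K_\infty$.
Lemma \ref{rellich} (ii) and \eqref{small} give $\int_{\Omega}Q(\nabla u)=o(E)$. For
admissible $\psi$, the same identity for $P$ and \eqref{model} give
$$
\int_{\{P>0\}}Q(\nabla P)=\int_{\R^d}\psi\,(|\nabla P|^2-K)(x',g(x'))\,dx'=o(E).
$$
The function $Q(\nabla P)$ tends to $(K_\infty-1)\partial_n\phi$, which vanishes on
$\R^d$. So $\int_\Omega Q(\nabla P)=o(E)$ by \eqref{layer}. The function $Q(\xi)$ is
quadratic in $\xi$, and its $\xi$-gradient at $e_n$ is $-2\nabla\phi$. As $\nabla v$
is bounded in $L^2$, we conclude that
$$
0=\lim\frac1E\int_\Omega\bigl(Q(\nabla P+E\nabla v)-Q(\nabla P)\bigr)
=-2\int_{\mathbb H^+}\nabla w\cdot\nabla\phi .
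$$
By Lemma \ref{liouville}, $w$ is a polynomial.

\smallskip
\emph{Step 5: case {\rm (c)}.}
Write $S=(S^1,\dots,S^n)$. Since $|\nu|=1$, the hypothesis and (F2) show that $S$ is
slow, and we may assume that it tends to a constant unit vector $S_\infty$. For
$j\le d$ let $\Psi=\partial_j(\phi S^n)-\partial_n(\phi S^j)$. The Gauss--Green
formula gives
\begin{align*}
\int_\Omega\Psi&=\int\phi\,(S^j\nu_n-S^n\nu_j)\,d\sigma=o(E),\\
\int_{\{P>0\}}\Psi&=\int_{\R^d}\psi\,(S^j+S^n\partial_jg)(x',g(x'))\,dx' .
\end{align*}
Taking $\int\psi\ne0$ and passing to the limit, we get $S^j_\infty=0$. So
$S_\infty=\pm e_n$ and $\Psi\to\pm\partial_j\phi$. For admissible $\psi$, both
integrals are $o(E)$, and \eqref{layer} yields $\int_{\R^d}w\,\partial_j\psi\,dx'=0$.
Hence $w(\cdot,0)$ is a polynomial, and Lemma \ref{liouville} applies.

\smallskip
\emph{Step 6: case {\rm (d)}.}
Fix a power of two $L\ge1$. By \eqref{small} there are unit vectors $e$, with
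orthogonal projections $\pi$ onto $e^\perp$, and polynomials $q$ of degree at most
$m$ and slope at most $1$, such that $y\cdot e=q(\pi y)+o(E)$ on
$\Sigma\cap B(0,L)$. Since $\Sigma\to\R^d$, the slope bound forces
$e\cdot e_n\to c\ne0$. Thus $\{P^+=0\}$ is also a graph $y\cdot e=\tilde g(\pi y)$,
and $\nabla\tilde g$ is slow as in Step 2. For $y\in\Sigma\cap B(0,L)$,
$$
-Ev^+(y)=P^+(y)=(c+o(1))\bigl(q(\pi y)-\tilde g(\pi y)+o(E)\bigr).
$$
The line in direction $e$ through any point $(x',0)$ with $|x'|\le L/2$ meets
$\Sigma$ at distance $o(1)$ from that point. Therefore
$(q-\tilde g)(\pi(x',0))/E\to-w^+(x',0)/c$ uniformly for $|x'|\le L/2$. The
derivatives of order $m+1$ of the left side tend to zero. As $L$ is arbitrary,
$w^+(\cdot,0)$ is a polynomial. The same argument applies to $w^-$, and Lemma
\ref{liouville} completes the proof.
\end{proof}

\begin{remark}\label{local}
In the original units, this proof uses only points within a bounded distance of
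$X_0$. It therefore gives the following local statement. Let $R\ge1/\delta$. Assume
the flatness and one of (a)--(d) only for $x\in\Sigma\cap B(x_0,3R)$, and assume that
$W(x,r)\ge1$ for $x\notin B(x_0,R)$. Then the conclusion holds in $B(x_0,2R)$. Indeed,
take the supremum defining $M$ over $B(x_0,2R)$. Since $\alpha_m\le1$ there, the
point $X_0$ lies in $B(x_0,R)$ as soon as $M>2$.
\end{remark}

\section{Characterizations of Besov regularity}\label{5}

We first show that a weighted bound for $\alpha_m$ produces Besov boundary values.

\begin{proposition}\label{trace}
Under the assumptions of Lemma {\rm\ref{taylor}}, suppose that
$\|W\|_{s,p}<\infty$. Then $\Sigma$ is Ahlfors regular, $\omega$ and $\sigma$ are
mutually absolutely continuous, and both $\nu$ and $\log(d\omega/d\sigma)$ belong to
$\cB^s_p(\Sigma)$.
\end{proposition}

\begin{proof}
Near $\Sigma$, put $\Phi=(\log|\nabla u|,\nabla u/|\nabla u|)$. Lemma \ref{taylor} (i)
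and the chain rule give
\begin{equation}\label{Phi}
\rho^j|\nabla^j\Phi|\lesssim W^{j/m}\qquad(1\le j\le m).
\end{equation}
Let $G_r$ be formed from $\lambda=W^{1/m}$, which lies in some $\ell^q(\cD)$. For
$y\in\Sigma\cap B(x,r)$ and dyadic $t\le r$, summing \eqref{Phi} with $j=1$ over the
intermediate scales gives
\begin{equation}\label{chain}
|\Phi(A(y,t))-\Phi(A(x,r))|\le CG_r(y).
\end{equation}
By (F3), $\omega(B(y,t))\asymp t^d|\nabla u(A(y,t))|$. Hence Lemma \ref{tail} (i)
with $\mu=\omega$ shows that
$$
\int_{B(x,r)}\frac{t^d}{\omega(B(y,t))}\,d\omega(y)
\lesssim r^d\fint_{B(x,r)}e^{CG_r}d\omega\lesssim r^d .
$$
By doubling, the left side is $\gtrsim Nt^d$ if $\Sigma\cap B(x,r/2)$ contains $N$
points that are $t$-separated. Letting $t\to0$, we get
$\sigma(B(x,r/2))\lesssim r^d$. Together with (F2), this is Ahlfors regularity.

Lemma \ref{tail} now applies to both $\omega$ and $\sigma$, so $G_1<\infty$ almost
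everywhere for both measures. At such a point $y$, the ratio $\omega(B(y,t))/t^d$ is
bounded, whence $\omega\ll\sigma$. By \eqref{Phi} and \eqref{chain}, $\Phi$ also has
a finite nontangential limit at $y$. By Lemma \ref{rellich} (i), this limit is
$(\log(d\omega/d\sigma),\pm\nu)$ $\sigma$-a.e. In particular $\sigma\ll\omega$.

For $z\in\cD$ let $T_z$ be the Taylor polynomial of degree $m-1$ of $\Phi$ at $A(z)$.
Take $\eta_z\in C_c^\infty(B_z)$ with $\eta_z\ge0$,
$|\nabla^i\eta_z|\le C_i2^{ij}$ for $z\in\cD_j$, and $\sum_{z\in\cD_j}\eta_z=1$ on
$\Sigma$. Define
$$
f_0=\sum_{z\in\cD_0}\eta_zT_z,\qquad
f_j=\sum_{z\in\cD_j,\ \zeta\in\cD_{j-1}}\eta_z\eta_\zeta(T_z-T_\zeta)\quad(j\ge1).
$$
If $B_z$ meets $B_\zeta$, then \eqref{remainder} and \eqref{Phi} with $j=m$ give
$2^{-ij}|\nabla^i(T_z-T_\zeta)|\lesssim W(z)$ on $B_z$ for all $i$. Thus the
sequences \eqref{coeff} are $\lesssim W$. On $\Sigma$, the partial sum
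$f_0+\dots+f_j$ equals $\sum_{z\in\cD_j}\eta_zT_z$. By \eqref{Phi},
$\sup_{B_z}|T_z-\Phi(A(z))|\to0$ as $j\to\infty$. So the series converges to the
nontangential limit of $\Phi$ wherever that limit exists.
\end{proof}

\begin{theorem}\label{main}
There is $\delta(n)>0$ with the following property. Let $\Sigma$ be $\delta(n)$-flat,
let $0<p\le\infty$ and $s>0$ with $s\ge d/p$, and let $m=\lfloor s\rfloor+1$. Then
the following conditions are equivalent:
\begin{enumerate}
\item $\omega^+$ and $\omega^-$ are mutually absolutely continuous and
$\log(d\omega^-/d\omega^+)\in\cB^s_p(\Sigma)$;
\item $\Sigma$ is Ahlfors regular, $\omega^+$ and $\sigma$ are mutually absolutely
continuous, and $\log(d\omega^+/d\sigma)\in\cB^s_p(\Sigma)$;
\item $\Sigma$ is Ahlfors regular and $\nu\in\cB^s_p(\Sigma)$;
\item $\|\beta_m\|_{s,p}<\infty$;
\item $\rho^{-s}\alpha_m\in L^p(dX/\rho)$ on $\Omega^+\cap\{\rho<r_0\}$ for some
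$r_0>0$.
\end{enumerate}
Each of them implies that $\Sigma$ is vanishing flat.
\end{theorem}

\begin{proof}
Choose $\delta(n)$ so that Lemma \ref{taylor} and Theorem \ref{key} hold for the
parameters $(m,b)=(1,\frac12)$, and \eqref{harnack} holds with $\eps=1/12$. The five
conditions are preserved by dilation by a power of $2$, which shifts the generations
of $\cD$ and affects only finitely many terms. So we may normalize $\Sigma$ whenever
needed.

For $z=(x,r)\in\cD$, let $\lambda(z)$ be the supremum of $\alpha_m$ on
$\Omega^+\cap B_z\cap\{r/4\le\rho\le r/2\}$. These sets cover
$\Omega^+\cap\{\rho\le1/2\}$. The submean inequality for $p$-th powers of harmonic
functions, valid for all $p>0$, and Harnack's inequality show that (5) is equivalent
to $\|\lambda\|_{s,p}<\infty$.

We first prove that each condition implies vanishing flatness. Under (4), replacing a
polynomial by its affine part gives $\beta_1(x,tr)\lesssim t+t^{-1}\beta_m(x,r)$ for
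$0<t<1$. Each ball of radius $r\le1/2$ centered on $\Sigma$ lies in some $B_z$,
$z\in\cD$, of comparable radius, so $\beta_m\to0$ and hence $\beta_1\to0$ uniformly.
Under (1), (2), or (3), Lemma \ref{data} (i) and \eqref{envelope} provide a
$\frac12$-weight that tends to zero uniformly and satisfies (a), (b), or (c) of
Theorem \ref{key} at order one. In case (2), Lemma \ref{tail} (i) gives the required
condition $k\in L^4(\sigma)$. Hence $\alpha_1\to0$ uniformly at $\Sigma$. Under (5),
$\alpha_m\to0$ uniformly. If $m\ge2$, then \eqref{lower} with $j=1$ and arbitrarily
large $R$ again gives $\alpha_1\to0$. In these four cases $\alpha_1$ is dominated by
a $\frac12$-weight tending to zero, and Lemma \ref{taylor} (iii) gives $\beta_1\to0$.

Now fix $b\in(s,m)$, and dilate so that Lemma \ref{taylor} and Theorem \ref{key} apply
with $(m,b)$. We claim that each condition implies that
\begin{equation}\label{star}
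\alpha_m\le W\ \text{ on }\Omega^+\cap\{\rho\le1\}
\quad\text{for a $b$-weight $W$ with }\|W\|_{s,p}<\infty .
\end{equation}
For (1), (2), and (3), this follows from Lemma \ref{data} (ii) and Theorem \ref{key}.
For (4), it follows from Lemma \ref{weight} and Theorem \ref{key} (d). For (5), apply
Lemma \ref{weight} to $\lambda$.

Conversely, assume \eqref{star}. Then $\lambda\lesssim W$, which gives (5). Lemma
\ref{taylor} (iii) gives (4), and Proposition \ref{trace} gives (2) and (3). Since
$\beta_m\lesssim W$, Theorem \ref{key} (d) shows that $\alpha_m\lesssim W$ on
$\Omega^-$ as well. Proposition \ref{trace} then applies to $\omega^-$, and
$\log(d\omega^-/d\omega^+)=\log(d\omega^-/d\sigma)-\log(d\omega^+/d\sigma)$ belongs
to $\cB^s_p(\Sigma)$. This is (1).
\end{proof}

\begin{remark}
Ahlfors regularity is a consequence of (1), but it cannot be omitted from (2): the
non-Smirnov domains of \cite{DSS} can be taken arbitrarily flat and have constant
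Poisson kernel. Some flatness assumption is needed for $n\ge3$, because there are
singular cones, cut out by harmonic polynomials, on which $h$ is constant; see
\cite[Section 1]{En}.
\end{remark}

Without flatness, the singularities are confined to a small set.

\begin{theorem}\label{nonflat}
Let $\Omega^\pm$ be NTA domains satisfying condition {\rm (1)} of Theorem
{\rm\ref{main}}. There is a closed set $Z\subset\Sigma$ of upper Minkowski dimension
at most $n-3$, empty if $n=2$, such that every $x_0\in\Sigma\setminus Z$ has a
neighborhood $U$ with the following properties. The measure $\sigma$ is Ahlfors
regular at small scales on $\Sigma\cap U$, the normal $\nu$ agrees there with an
element of $\cB^s_p(\Sigma)$, and the part of $\|\beta_m\|_{s,p}$ coming from pairs
centered in $U$ is finite.
\end{theorem}

\begin{proof}
By Lemma \ref{data} (i), $\log h\in{\rm VMO}(\omega^+)$. For two-sided NTA domains,
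this implies that outside a closed set $Z$ of the stated size, $\Sigma$ is locally
Reifenberg flat with vanishing constant; see \cite[Section 4]{KT4} and
\cite[Sections 1 and 7]{BET}.

Fix $x_0\in\Sigma\setminus Z$ and $b\in(s,m)$. After a dilation we may assume that
$R\ge1/\delta$ and that $\Sigma$ is vanishing flat and $\delta$-normalized at the
points of $B(x_0,4R)$. Apply Lemmas \ref{weight} and \ref{data} (ii) to the pairs of
$\cD$ centered in this ball. We obtain a $b$-weight $W$, of finite norm on these
pairs, that satisfies (a) of Theorem \ref{key} for $x\in\Sigma\cap B(x_0,3R)$. Put
$$
W_0(z)=\sup\{1/\kappa(z,\zeta)\mid\zeta=(y,t),\ |y-x_0|\ge R\}.
$$
Then $W+W_0$ is a $b$-weight. We have $W_0(x,r)=1$ for $x\notin B(x_0,R)$, and
$W_0(x,r)\le r^b$ for $x\in B(x_0,R/2)$. By Remark \ref{local},
$\alpha_m\lesssim W+W_0\le2W$ in $B(x_0,R/2)$. The proofs of Lemma \ref{taylor} (iii)
and Proposition \ref{trace} use only points at bounded distance, so they apply in
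$B(x_0,R/3)$. Multiplying the series for $\nu$ by a smooth cutoff gives the assertion
with $U=B(x_0,R/4)$.
\end{proof}

\section{Relationship with integrable Teichm\"uller spaces}\label{6}

\begin{definition}
For $0<p<\infty$, a \emph{$p$-Weil--Petersson hypersurface} is a $\delta(n)$-flat
$\Sigma$ satisfying the conditions of Theorem \ref{main} with $s=d/p$.
\end{definition}

In this case (4) and (5) take the scale invariant forms
$$
\sum_{z\in\cD}\beta_m(z)^p<\infty,\qquad
\int_{\Omega^+\cap\{\rho<r_0\}}\alpha_m^p\,\frac{dX}{\rho^n}<\infty .
$$
The order $m=\lfloor d/p\rfloor+1$ increases as $p$ passes down through
$d,d/2,d/3,\dots$. The passage from first to second derivatives at $p=1$ in
\cite{MW} is the first of these steps in the plane.

\begin{proposition}\label{plane}
Let $d=1$ and $1\le p<\infty$, and let $F$ map the unit disk conformally onto the
Jordan domain $\Omega^+$. Then $\Sigma$ is $p$-Weil--Petersson in the above sense if
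and only if it represents a point of $T_p$, that is, $F$ has a quasiconformal
extension whose Beltrami coefficient is $p$-integrable for the hyperbolic area.
\end{proposition}

\begin{proof}
By \cite[Corollary 4.8]{MW}, the latter condition holds if and only if $\Sigma$ is a
quasicircle and $\log F'\in\widehat\cB_p$. Writing $N_F=F''/F'$, the condition
$\log F'\in\widehat\cB_p$ means that $\int|N_F|^p(1-|z|)^{p-2}<\infty$ if $p>1$, and
that $\int|N_F'|<\infty$ if $p=1$. Moreover $\widehat\cB_1\subset\widehat\cB_2$; see
\cite[Section 2]{MW}. A $\delta(2)$-flat curve is a quasicircle. Conversely, a curve
of $T_p$ is asymptotically conformal \cite[Theorem 11.1]{Po}, and so vanishing flat.

We may take $F(0)$ as the pole. Put $G(\zeta)=F(e^\zeta)$, so that
$2\pi\,u^+\circ G=-\operatorname{Re}\zeta$ and $N_G=1+e^\zeta N_F(e^\zeta)$. By
Koebe's theorem, $dX/\rho^2$ is comparable to the hyperbolic area and, near the
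boundary,
$$
\alpha_1\circ G\asymp|\operatorname{Re}\zeta|\,|N_G|,\qquad
\alpha_2\circ G\asymp|\operatorname{Re}\zeta|^2\,|N_G'-2N_G^2| .
$$
For $p>1$, the first relation identifies (5) with $\log F'\in\widehat\cB_p$. For
$p=1$, either condition implies that $N_G^2$ is integrable over a period near the
boundary. For (5) this follows from \eqref{star} and the bound
$\alpha_1^2\lesssim W$ of Lemma \ref{taylor} (i). The second relation then gives the
equivalence.
\end{proof}

Alberge and Brakalova \cite{AB} proved that the elements of $T_1$ are $C^1$
diffeomorphisms. The exponent $1$ keeps this role in all dimensions.

\begin{proposition}\label{threshold}
If $p\le1$, every $p$-Weil--Petersson hypersurface is of class $C^1$. In every
dimension there is a hypersurface that is $p$-Weil--Petersson for all $p>1$ and is not
a graph in any neighborhood of one of its points.
\end{proposition}

\begin{proof}
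Let $p\le1$, so that $m\ge2$. For dyadic $r$, let $a_j(r)$ be the supremum of
$\alpha_j$ on $\Omega^+\cap\{r/2<\rho\le r\}$. By \eqref{star} and
$\ell^p\subset\ell^1$, we have $\sum_ra_m(r)<\infty$. Inequality \eqref{lower} with
$j=1$ and $R=1/\rho(X)$ gives
$$
a_1(r)\lesssim r^{1-\eps}+\sum_{t\gtrsim r}(r/t)^{1-\eps}a_m(t),
$$
so $\sum_ra_1(r)<\infty$. Integrating $|\nabla\Phi|\lesssim\alpha_1/\rho$ along the
paths of (F1), we see that $\nabla u^+$ extends continuously to $\Sigma$ without
zeros. A second integration gives $\nabla u^+(x)\cdot(y-x)=o(|y-x|)$ uniformly for
$x,y\in\Sigma$. Together with flatness, this shows that $\Sigma$ is locally a $C^1$
graph.

For the example, take a smoothly embedded sphere that coincides with $\R^d$ near $0$.
Rotate each point $X$ in the $(x_1,x_n)$-plane by the angle $\vartheta(|X|)$, where
$\vartheta$ is smooth on $(0,\infty)$ and $\vartheta(t)=\log\log(1/t)$ for small $t$.
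On $B(x,|x|/2)$, this map differs from a rotation by a map whose derivatives of order
$j$ are $O(|x|^{1-j}/\log(1/|x|))$. Hence the image $\Sigma$ is vanishing flat and,
near $0$,
$$
\beta_m(x,r)\lesssim\Bigl(\frac r{r+|x|}\Bigr)^m\frac1{|\log(r+|x|)|}.
$$
Since $mp>d$, we get $\sum_\cD\beta_m^p\lesssim1+\sum_{j\ge1}j^{-p}<\infty$ for
$p>1$. Every line through $0$ meets $\Sigma\setminus\{0\}$ arbitrarily close to $0$,
so $\Sigma$ is not a graph there.
\end{proof}

\end{document}
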